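\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\eps}{\varepsilon}

\title{Matroid Intersection in Random-Order Streams:\\
A $4/3$ Approximation and a Separation from Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two matroids whose elements arrive in uniformly random order, we want to find a large common independent set in one pass. The best ratio known for this problem was $3/2+\eps$ [Huang and Sellier, 2024]. We give a $4/3$ approximation in expectation that stores $O(\mu)$ elements, where $\mu$ is the size of an optimal solution.

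For matching, a $1+\eps$ approximation was recently obtained in this model [Farhadi, Hajiaghayi, and Mahdavi, 2026]. We prove that this cannot be extended to matroid intersection: even for binary matroids, any ratio below $(2+\sqrt6)/4\approx1.112$ requires $\mu^{1+\Omega(1/\log\log\mu)}$ bits.

Our algorithm rests on a structural result about weighted covers. The same result gives a robust sparsifier with at most $6\mu$ elements and ratio exactly $3/2$, where $O(\mu/\eps)$ elements and ratio $3/2+\eps$ were known.
\end{abstract}

\section{Introduction}

Let $\M_1$ and $\M_2$ be matroids on a ground set $V$ of $n$ elements. For $X\subseteq V$, let $\mu(X)$ be the largest size of a subset of $X$ that is independent in both, and put $\mu=\mu(V)$. Computing $\mu$ is the matroid intersection problem, which Edmonds~\cite{Edmonds} solved in polynomial time. We are interested in settings where most elements have to be thrown away before the rest of the input is known.

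Huang and Sellier~\cite{HS} introduced a sparsifier for this purpose, the Density-Constrained Subset. It has $O(\mu/\eps)$ elements and yields a $3/2+\eps$ approximation, both for one-way communication and for random-order streams. We improve both results and prove a limit on further improvement.

\paragraph*{Structural Result for Weighted Covers}
By Edmonds' theorem, $\mu(W)$ is the least total rank of two flats, one in each matroid, that together contain $W$. We give the two ranks different weights, and say that an element \emph{improves} $W$ if adding it raises the least weighted cost for some pair of weights in a fixed finite list. Theorem~\ref{thm:structure} bounds what is lost by keeping $W$ and the elements that improve it. The bound is stronger when few elements of the optimal solution are improving, and this is what we exploit in random-order streams.

\paragraph*{Application to One-Way Communication}
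Alice holds $V_A\subseteq V$ and sends one message to Bob, who holds $V_B=V\setminus V_A$ and must output a common independent set. By the next theorem, Alice can send $6\mu$ elements and Bob obtains a $3/2$ approximation.

\begin{theorem}\label{thm:sparsifier}
For every $X\subseteq V$ one can compute in polynomial time a set $H\subseteq X$ with $|H|\le6\mu(X)$ such that $\mu(X\cup Y)\le\frac32\,\mu(H\cup Y)$ for all $Y\subseteq V$.
\end{theorem}

The size is optimal up to the constant factor. The ratio is optimal for messages of near-linear size, already for bipartite matching~\cite{GKK}.

\paragraph*{Application to Random-Order Streams}
Here the elements are read once, in uniformly random order. As in~\cite{HS}, the length $n$ is known, and the matroids are accessed through independence queries on elements held in memory. Our main result is the following.

\begin{theorem}\label{thm:stream}
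There is a one-pass polynomial-time algorithm for random-order streams that never stores more than $O(\mu)$ elements and returns a common independent set of expected size at least $\frac34\mu$.
\end{theorem}

The algorithm of~\cite{HS} has ratio $3/2+\eps$ and stores $O(\mu\log n\log k/\eps^3)$ elements, where $k$ is the smaller of the two ranks. It also comes with a tail bound, whereas we only bound the expectation. The constant in our $O(\mu)$ is absolute but large.

Following Bernstein~\cite{Bernstein}, that algorithm learns a rule from a short prefix and then stores the elements that violate it. Ours adds new rules throughout the stream and never drops one. As time passes, more of the optimal solution is in memory, so Theorem~\ref{thm:structure} gives a stronger bound. On the other hand, an element selected by a late rule may already have gone by. A potential function balances these two effects.

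\paragraph*{A Lower Bound}
For matching, Farhadi, Hajiaghayi, and Mahdavi~\cite{FHM} achieve $1+\eps$ in random-order streams with near-linear space, for every fixed $\eps>0$. The natural hope is that the same holds for matroid intersection. It does not.

\begin{theorem}\label{thm:lower}
For every $\eps>0$ and infinitely many $N$, there are two binary matroids of rank $\Theta(N)$ on a universe of size $N^{O(1)}$ with the following property. Suppose that a one-pass algorithm, given any subset $V$ of the universe in random order, returns a common independent subset of $V$ of expected size at least $(2\sqrt6-4+\eps)\,\mu(V)$. Then it uses $N^{1+\Omega(1/\log\log N)}$ bits of memory.
\end{theorem}

The algorithm may know the matroids and use unlimited time, and an invalid output counts as empty. Thus the best ratio achievable in near-linear space lies between $1/(2\sqrt6-4)=(2+\sqrt6)/4$ and $4/3$. We do not determine its exact value.

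\paragraph*{Weighted Covers and Principal Partitions}
Optimal covers for different weights are nested. This is the classical principal partition of a pair of (poly)matroids~\cite{Nakamura,Fujishige}; in~\cite{HS} the principal partition of each matroid is used separately. Lemma~\ref{lem:nest} and the block decomposition in Lemma~\ref{lem:skeleton} belong to that theory, and we prove them for completeness. The set $H$ in Theorem~\ref{thm:sparsifier} is a matroid analogue of the matching skeleton of Goel, Kapralov, and Khanna~\cite{GKK}.

\paragraph*{Related Work}
In adversarial order the greedy ratio $2$ is optimal, even for matching~\cite{AJX}. With $O(1/\eps^2)$ passes, matroid intersection admits a $1+\eps$ approximation~\cite{HK}. For one pass in random order, Guruganesh and Singla~\cite{GS} were the first to go below $2$, and Dudeja and Grilnberger~\cite{DG} extended the approach of~\cite{HS} to weighted instances. We know of no earlier ratio below $3/2$ for general matroids.

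For matching in random order, the ratio $3/2+\eps$ of~\cite{Bernstein} was slightly improved by Assadi and Behnezhad~\cite{AB}. A first version of~\cite{FHM} reached $1/0.71295\approx1.403$. Its current version, like our algorithm, accumulates selection rules, but it fixes all of them in a short prefix by estimating local subgraph counts.

Our lower bound starts from the hard instance of~\cite{GKK}. The idea of hiding its special matching with gadgets of logarithmic size is from~\cite{AB}, where parity gadgets exclude ratios $1+O(1/\log n)$. We use random subspaces instead, which act as a ramp secret-sharing scheme~\cite{BM} and cost only a constant factor.

\section{Weighted Covers}

We write $r_l$ and $\spn_l$ for the rank and span in $\M_l$, and $X+e$ for $X\cup\{e\}$. A \emph{flat} is a set equal to its span. See~\cite{Schrijver} for background.

\begin{definition}
A \emph{cover} of $X$ is a pair $(F_1,F_2)$, with $F_l$ a flat of $\M_l$, such that $X\subseteq F_1\cup F_2$. For $a,b>0$, let $\nu_{a,b}(X)$ be the minimum of $a\,r_1(F_1)+b\,r_2(F_2)$ over the covers of $X$. An element $e$ \emph{improves $X$ at $(a,b)$} if $\nu_{a,b}(X+e)>\nu_{a,b}(X)$.
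\end{definition}

Equivalently, $e$ improves $X$ at $(a,b)$ when no $(a,b)$-optimal cover of $X$ contains $e$. We have $\nu_{a,b}(X)=\min_{U\subseteq X}\,(a\,r_1(U)+b\,r_2(X\setminus U))$, so this value can be computed by submodular function minimization. Edmonds' theorem states that $\nu_{1,1}(X)=\mu(X)$, and hence $\nu_{a,b}(X)\le\max(a,b)\,\mu(X)$.

We use two other standard min-max theorems. For $w:V\to\mathbb R_{\ge0}$, let $\hat r_l(w)=\int_0^\infty r_l(\{w>s\})\,ds$, which is the maximum weight of an independent set of $\M_l$.

\begin{proposition}[\cite{Edmonds,Frank,Schrijver}]\label{prop:minmax}
\begin{enumerate}[(i)]
\item For $\rho>0$, the maximum of $x(V)$ over all $x\ge0$ with $x(Z)\le r_1(Z)$ and $x(Z)\le\rho\,r_2(Z)$ for every $Z\subseteq V$ equals $\nu_{1,\rho}(V)$.
\item For $w\ge0$, the maximum weight of a common independent set is the minimum of $\hat r_1(w_1)+\hat r_2(w_2)$ over all $w_1,w_2\ge0$ with $w_1+w_2\ge w$.
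\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:nest}
Let $(F_1,F_2)$ and $(F'_1,F'_2)$ be optimal covers of $X$ for $(a,b)$ and $(a',b')$, where $a/b<a'/b'$. Then $F'_1\subseteq F_1$ and $F_2\subseteq F'_2$.
\end{lemma}
\begin{proof}
Scale so that $b=b'=1$. Put $x=r_1(F_1\cup F'_1)-r_1(F_1)$ and $y=r_2(F_2)-r_2(F_2\cap F'_2)$. Comparing $(F_1,F_2)$ with the cover $(\spn_1(F_1\cup F'_1),F_2\cap F'_2)$ gives $ax\ge y$. Comparing $(F'_1,F'_2)$ with $(F_1\cap F'_1,\spn_2(F_2\cup F'_2))$ and using submodularity gives $y\ge a'x$. As $a<a'$, we get $x=y=0$.
\end{proof}

\section{Weighted Covers and Matroid Intersection}

For $0<\kappa<1$, let $\sigma_\kappa=\min(2\kappa,\,2\sqrt\kappa-\kappa)$.

\begin{theorem}\label{thm:structure}
Let $\kappa\in(0,1)$ be rational and let $\eps>0$. There is a finite set $\Lambda(\kappa,\eps)$ of pairs of positive integers $(a,b)$, all with $\kappa\le a/b\le1/\kappa$, such that the following holds for any two matroids. Let $W\subseteq B\subseteq V$, let $I$ be a common independent set, and let $I^+$ consist of the elements of $I$ that improve $W$ at some pair of $\Lambda(\kappa,\eps)$. If $I^+\subseteq B$, then
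\[\mu(B)\ \ge\ \sigma_\kappa\,|I\setminus I^+|+(1-\kappa)\,|I^+|-\eps|I|.\]
\end{theorem}

\begin{proof}
We give every element a level in each matroid, using a chain of optimal covers of $W$. We then compare this chain with an optimal cover of $B$, and distribute $\mu(B)$ among the elements of $I$ according to their levels.

\emph{Levels.} On $[0,1]$ define
\[h(p)=\min\Big(1,\frac{\kappa}{1-p}\Big),\qquad z(p)=p\,h(p),\qquad w(p)=1-(1-p)h(p)=\max(p,1-\kappa),\]
with $h(1)=1$. These functions are nondecreasing, and $w\ge z$. Moreover $h$ is $(1/\kappa)$-Lipschitz and $z$ is $(2/\kappa)$-Lipschitz. Since $z(p)=\min(p,\kappa p/(1-p))$, the sum $z(p)+z(1-p)$ is the least of
\[1,\qquad p+\kappa\tfrac{1-p}{p},\qquad 1-p+\kappa\tfrac{p}{1-p},\qquad \kappa\big(\tfrac{p}{1-p}+\tfrac{1-p}{p}\big).\]
By the AM--GM inequality,
\begin{equation}\label{eq:z}
z(p)+z(1-p)\ge\sigma_\kappa .
\end{equation}

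Choose an integer $L$ such that $\eta=2/(\kappa L)\le\eps/4$, and rationals $\kappa\le h_1<\dots<h_L\le1$ with $|h_i-h(i/L)|\le1/L$. Let $\Lambda(\kappa,\eps)$ consist of the pairs $(h_i,h_{L+1-i})$, scaled to be integral. For $1\le i\le L$, let $(P_1^i,P_2^{L+1-i})$ be an optimal cover of $W$ for the $i$-th pair. Put $P_l^0=V$ and $P_l^{L+1}=\emptyset$. By Lemma~\ref{lem:nest}, $P_l^0\supseteq P_l^1\supseteq\dots\supseteq P_l^{L+1}$. The \emph{level} of $e$ in $\M_l$ is $\ell_l(e)=\max\{i:e\in P_l^i\}$.

Every $e\in W$ satisfies $\ell_1(e)+\ell_2(e)\ge L$, as is seen from the cover with index $\ell_1(e)+1$. Now let $e\in I\setminus I^+$. For each $i$, some optimal cover for the $i$-th pair contains $e$, so $e\in P_1^{i-1}\cup P_2^{L-i}$ by Lemma~\ref{lem:nest}. Taking $i=\ell_1(e)+2$ gives
\begin{equation}\label{eq:levels}
\ell_1(e)+\ell_2(e)\ge L-2\qquad\text{for all }e\in I\setminus I^+ .
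\end{equation}
Both inequalities are trivial when the chosen index exceeds $L$.

\emph{Comparison with a cover of $B$.} Let $(F_1,F_2)$ be a cover of $B$ with $r_1(F_1)+r_2(F_2)=\mu(B)$. Define
\[d_l^i=r_l(P_l^i\cup F_l)-r_l(F_l),\qquad c_l^i=r_l(P_l^i)-d_l^i,\]
and write $\Delta c_l^i=c_l^i-c_l^{i+1}$ and $\Delta d_l^i=d_l^i-d_l^{i+1}$. Submodularity, applied to $P_l^i$ and $P_l^{i+1}\cup F_l$, shows that the set $G_l^i=P_l^{i+1}\cup(F_l\cap P_l^i)$ satisfies
\begin{equation}\label{eq:G}
0\le r_l(G_l^i)-r_l(P_l^{i+1})\le\Delta c_l^i,\qquad\text{hence}\qquad r_l(P_l^i)-r_l(G_l^i)\ge\Delta d_l^i\ge0 .
\end{equation}
Fix $0\le i<L$. We claim that $W\subseteq G_1^i\cup G_2^{L-i}$. An element $e\in W$ with $\ell_1(e)>i$ lies in $P_1^{i+1}$. One with $\ell_1(e)<i$ lies in $P_2^{L-i+1}$. One with $\ell_1(e)=i$ lies in $P_1^i\cap P_2^{L-i}$ and in $F_1\cup F_2$. This proves the claim. Since $(P_1^{i+1},P_2^{L-i})$ is optimal for $(h_{i+1},h_{L-i})$, inequality~\eqref{eq:G} gives
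\[h_{i+1}\,\Delta c_1^i\ \ge\ h_{L-i}\,\Delta d_2^{L-i}.\]
The same holds with the two matroids exchanged. Multiply these inequalities by $1-i/L$ and sum them. As $\mu(B)=\sum_l\sum_{i=0}^L\Delta c_l^i$, we obtain
\begin{equation}\label{eq:sum}
\mu(B)\ \ge\ \sum_{l=1}^2\sum_{i=0}^L\big(w_i\,\Delta c_l^i+z_i\,\Delta d_l^i\big),
\end{equation}
where $w_i=1-h_{i+1}(1-i/L)$ and $z_i=h_i\,i/L$, with $w_L=1$ and $z_0=0$. These coefficients are at least $\bar w_i=\max(0,w(i/L)-\eta)$ and $\bar z_i=\max(0,z(i/L)-\eta)$ respectively, and both of the latter are nondecreasing in $i$.

\emph{Distribution among the elements of $I$.} Scan $I$ by decreasing level $\ell_l$, and greedily select a set $I_l\subseteq I\setminus F_l$ that is independent in $\M_l/F_l$. For every $i$ we then have $|I_l\cap P_l^i|=r_l((I\cap P_l^i)\cup F_l)-r_l(F_l)\le d_l^i$, and
\[|(I\setminus I_l)\cap P_l^i|=r_l(I\cap P_l^i)+r_l(F_l)-r_l((I\cap P_l^i)\cup F_l)\le c_l^i .\]
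The last step holds because $r_l(Z)-r_l(Z\cup F_l)$ is nondecreasing in $Z$. Summation by parts in~\eqref{eq:sum} now yields
\[\mu(B)\ \ge\ \sum_{l=1}^2\Big(\sum_{e\in I\setminus I_l}\bar w_{\ell_l(e)}+\sum_{e\in I_l}\bar z_{\ell_l(e)}\Big).\]
An element of $I^+$ lies in $B\subseteq F_1\cup F_2$, so it is missing from $I_1$ or from $I_2$, and it contributes at least $1-\kappa-\eta$. An element of $I\setminus I^+$ contributes at least $z(\ell_1(e)/L)+z(\ell_2(e)/L)-2\eta$. By~\eqref{eq:z} and~\eqref{eq:levels}, this is at least $\sigma_\kappa-4\eta$.
\end{proof}

\section{Application to One-Way Communication}

Alice sends a set that has the same weighted cover values as her input. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:skeleton}
For every $X\subseteq V$ one can compute in polynomial time a set $H\subseteq X$ with $|H|\le6\mu(X)$ such that $\nu_{1,\rho}(H)=\nu_{1,\rho}(X)$ for all $\rho\in[1/3,3]$.
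\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sparsifier}]
Take $H$ from Lemma~\ref{lem:skeleton}. No element of $X$ improves $H$ at a pair whose ratio is in $[1/3,3]$. Apply Theorem~\ref{thm:structure} with $\kappa=1/3$, $W=H$, $B=H\cup Y$, and $I$ an optimal solution in $X\cup Y$. Then $I^+\subseteq Y$ and $\sigma_\kappa=1-\kappa=2/3$. So $\mu(H\cup Y)\ge(2/3-\eps)\,\mu(X\cup Y)$ for every $\eps>0$.
\end{proof}

\section{Application to Random-Order Streams}

Let $\eps>0$ be a small constant and $T$ a large constant, both fixed at the end of the section. Put $\Lambda=\Lambda(4/9,\eps)\cup\Lambda(49/64,\eps)$ and $C=\sum_{(a,b)\in\Lambda}\max(a,b)$. In this section, ``improves'' means ``improves at some pair of $\Lambda$''. For $\theta\in\{1/3,1/8\}$ and $\kappa=(1-\theta)^2$ we have $\sigma_\kappa=1-\theta^2$, so the conclusion of Theorem~\ref{thm:structure} gives
\begin{equation}\label{eq:theta}
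\mu(B)\ \ge\ (1-\theta^2-\eps)\,|I|-(1-2\theta)\,|I^+| .
\end{equation}

\begin{algorithm}[h]
\caption{Matroid intersection in a random-order stream}\label{alg}
\begin{algorithmic}[1]
\State insert $T$ markers at uniformly random positions of the stream; $W\gets\emptyset$
\For{each symbol of the stream}
  \If{it is the $j$-th marker}
    \State record the \emph{snapshot} $W_j\gets W$
  \ElsIf{it is an element that improves $W$ or improves a recorded snapshot}
    \State add it to $W$
  \EndIf
\EndFor
\State \Return a maximum common independent subset of $W$
\end{algorithmic}
\end{algorithm}

Since $W$ only grows, a snapshot is just a pointer into it. We first bound the memory in expectation, and make the bound worst-case later.

\begin{lemma}\label{lem:space}
We have $|W_1|\le C\mu$, and the final set $W$ satisfies $\E|W|\le(T+1)C\mu$.
\end{lemma}
\begin{proof}
Call an arrival \emph{fresh} if it improves the current $W$. It then raises the integer $\sum_{(a,b)\in\Lambda}\nu_{a,b}(W)\le C\mu$, so there are at most $C\mu$ fresh arrivals. This bounds $|W_1|$.

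Just before position $i$, let $n_i$ be the number of unread symbols, and $k_i$ the number of unread elements that improve $W$. The next symbol is fresh with probability $k_i/n_i$. It is a marker with probability at most $T/n_i$, and in that case exactly $k_i$ later elements improve the new snapshot. So the expected number of elements stored because of snapshots is at most $T\,\E\sum_ik_i/n_i\le TC\mu$.
\end{proof}

\paragraph*{Undecided elements}
For the analysis, give all elements and markers independent uniform arrival times in $[0,1]$. Until the proof of Theorem~\ref{thm:stream}, we condition on the marker times $t_1<\dots<t_T$, and put $t_0=0$ and $t_{T+1}=1$. Fix an optimal solution $O$. Let $A_0=O$ and $B_0=\emptyset$, and for $j\ge1$ define
\begin{align*}
D_j&=\{e\in A_{j-1}\setminus W_j: e\text{ improves }W_j\},& A_j&=A_{j-1}\setminus(W_j\cup D_j),\\
X_j&=\{e\in D_1\cup\dots\cup D_j: e\text{ arrives after }t_j\},& B_j&=W_j\cup X_j.
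\end{align*}
Every element of $B_j$ is eventually stored, and $B_{j-1}\subseteq B_j$. The elements of $A_j$ are \emph{undecided}: they are not in memory, no snapshot has asked for them, and they may or may not have gone by.

Let the history $\mathcal H_j$ consist of the elements stored up to time $t_j$ with their arrival times, together with $X_1,\dots,X_{j-1}$. It determines $D_j$ and $A_j$.

\begin{lemma}\label{lem:indep}
Given $\mathcal H_j$, the elements of $A_{j-1}\setminus W_j$ have independent arrival times, and each of them has arrived by time $t_j$ with probability at most $t_j$.
\end{lemma}
\begin{proof}
A discarded element has no effect on the algorithm. Fix a possible record of the elements stored up to $t_j$ and their times. For each other element $e$, the record determines the set $Z_e\subseteq[0,t_j]$ of times at which $e$ would have been stored. The record occurs exactly when the stored elements arrive at the recorded times and every other $e$ arrives outside $Z_e$. The rest of $\mathcal H_j$ only constrains the times of elements outside $A_{j-1}$. So the times in question are independent and uniform on the sets $[0,1]\setminus Z_e$. Finally, $(t_j-|Z_e|)/(1-|Z_e|)\le t_j$.
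\end{proof}

The sets $X_j$ and $A_j$ are disjoint subsets of $O$, and in expectation $(1-t_j)\mu$ elements of $O$ arrive after $t_j$. Therefore Lemma~\ref{lem:indep} implies
\begin{equation}\label{eq:future}
\E\big[\,|X_j|+(1-t_j)|A_j|\,\big]\le(1-t_j)\,\mu .
\end{equation}

\paragraph*{The potential function}
We value an undecided element at a discount. For disjoint sets $B,A$ and $\lambda\in[0,1]$, let
\[m_\lambda(B,A)=\max\{\,|I|-\lambda|I\cap A| : I\subseteq B\cup A\text{ common independent}\,\}.\]
The next lemma limits the value of an element that is useless to $B$ on its own. In a graph it says that an augmenting path through such an element must also use a discounted edge.

\begin{lemma}\label{lem:exchange}
If $e\notin B\cup A$ and $\mu(B+e)=\mu(B)$, then $m_\lambda(B+e,A)\le m_\lambda(B,A)+1-\lambda$.
\end{lemma}

The coefficients of the potential are supplied by the following lemma. Let $\theta(t)=1/3$ for $t\le7/9$ and $\theta(t)=1/8$ for $t>7/9$.

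\begin{lemma}\label{lem:coeff}
There are continuous, piecewise smooth functions $\alpha>0$, $\beta$ and $Q$ on $[0,1]$ such that, with $\gamma=\alpha-Q$ and $u=\alpha+\beta$:
\begin{enumerate}[(i)]
\item $\alpha(0)=1$, $\beta(0)=Q(0)=0$, and $-4\le\gamma'\le0$, $\gamma(1)=0$;
\item $\beta'\ge0$, $\alpha'=-(1-\theta^2)\beta'$, and $Q'=(1-2\theta)(1-t)\beta'$;
\item $t\gamma\le Q$ and $\gamma\le(1-t)u$;
\item $(1-Q(1))/u(1)>3/4$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}. With $\lambda(t)=Q(t)/\alpha(t)\in[0,1]$, define
\[\Psi_t(B,A)=\alpha(t)\,m_{\lambda(t)}(B,A)+\beta(t)\,\mu(B).\]
Then $\Psi_0(B_0,A_0)=\mu$. Since $\lambda(1)=1$, we also have $\Psi_1(B,A)=u(1)\,\mu(B)$. We show that the potential loses nothing in expectation at a marker, and little between markers.

\begin{lemma}\label{lem:marker}
For $1\le j\le T$, we have $\E\,\Psi_{t_j}(B_j,A_j)\ge\E\,\Psi_{t_j}(B_{j-1},A_{j-1})$.
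\end{lemma}
\begin{proof}
Condition on $\mathcal H_j$ and write $t=t_j$. Passing from $(B_{j-1},A_{j-1})$ to $(B_{j-1}\cup W_j,A_{j-1}\setminus W_j)$ cannot decrease $\Psi_t$. To reach $(B_j,A_j)$, examine the elements $e\in D_j$ one at a time, and let $(B,A)$ be the current pair. If $e$ has already arrived, it is deleted from $A$, and the potential drops by some $\delta^-\ge0$. Otherwise it moves from $A$ to $B$, and the potential rises by some $\delta^+\ge0$. By Lemma~\ref{lem:indep}, it suffices to show that $t\delta^-\le(1-t)\delta^+$.

We may assume $\delta^->0$. Then a set attaining $m_\lambda(B,A)$ contains $e$, so
\begin{equation}\label{eq:move}
m_\lambda(B+e,A\setminus\{e\})\ge m_\lambda(B,A)+\lambda .
\end{equation}
Suppose first that $\mu(B+e)>\mu(B)$. Then $\delta^+\ge Q+\beta=u-\gamma$ and $\delta^-\le\alpha(1-\lambda)=\gamma$, so the claim follows from $\gamma\le(1-t)u$.

Suppose now that $\mu(B+e)=\mu(B)$. Lemma~\ref{lem:exchange} and~\eqref{eq:move} give $m_\lambda(B,A)\le m_\lambda(B,A\setminus\{e\})+1-2\lambda$. Hence $\delta^-\le\alpha(1-2\lambda)=\gamma-Q$, while $\delta^+\ge Q$. The claim follows from $t\gamma\le Q$.
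\end{proof}

\begin{lemma}\label{lem:drift}
Let $\xi=\max_j(t_{j+1}-t_j)$. For $1\le j\le T$,
\[\E\big[\Psi_{t_{j+1}}(B_j,A_j)-\Psi_{t_j}(B_j,A_j)\big]\ \ge\ -\mu\int_{t_j}^{t_{j+1}}\big(Q'+(\eps+\xi)\beta'\big)\,dt .\]
\end{lemma}
\begin{proof}
Let $I$ attain $m_{\lambda(t_j)}(B_j,A_j)$. For every $t$, the potential $\Psi_t(B_j,A_j)$ is at least $\alpha(t)|I|-Q(t)|I\cap A_j|+\beta(t)\mu(B_j)$, with equality at $t_j$. By Lemma~\ref{lem:coeff}(ii), the derivative of this expression is
\[\beta'\cdot\big(\mu(B_j)-(1-\theta^2)|I|-(1-2\theta)(1-t)|I\cap A_j|\big).\]
No element of $W_j\cup A_j$ improves $W_j$. So~\eqref{eq:theta} applies to $W_j\subseteq B_j$, with $I^+\subseteq X_j$. For $t\ge t_j$ the derivative is therefore at least
\[-\beta'\cdot\big(\eps\mu+(1-2\theta)(|X_j|+(1-t_j)|A_j|)\big).\]
Take expectations, apply~\eqref{eq:future} and $1-t_j\le1-t+\xi$, and integrate.
\end{proof}

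\begin{proof}[Proof of Theorem~\ref{thm:stream}]
We have $\Psi_{t_1}(B_0,A_0)=\gamma(t_1)\mu\ge(1-4\xi)\mu$. Chain Lemmas~\ref{lem:marker} and~\ref{lem:drift}, use that $B_T$ is contained in the final set $W$, and average over the marker times. This gives
\[u(1)\,\E\,\mu(W)\ \ge\ \big(1-Q(1)-\beta(1)\,\eps-(\beta(1)+4)\,\E\xi\big)\,\mu .\]
As $T\to\infty$, $\E\xi$ tends to $0$. By Lemma~\ref{lem:coeff}(iv), we can fix absolute constants $\eps,\eta>0$ and $T$ such that $\E\,\mu(W)\ge(3/4+2\eta)\mu$.

It remains to bound the memory in the worst case. Let $K=2T(T+1)C/\eta^2$. After the first marker, stop storing elements once $|W|\ge K(|W_1|+1)$. By Lemma~\ref{lem:space}, the memory is then $O(\mu)$.

An element that arrives before the first marker is stored, or it lies in an optimal cover of the current $W$. In both cases it lies in $\spn_1(W_1)\cup\spn_2(W_1)$. So at most $2|W_1|$ elements of $O$ precede the first marker. Among the $\mu+T$ symbols formed by $O$ and the markers, one of the first $\lfloor\eta\mu/T\rfloor$ is a marker with probability at most $\eta$. Outside this event, $|W_1|+1\ge\eta\mu/(2T)$, and the cap is at least $(T+1)C\mu/\eta$. By Lemma~\ref{lem:space} and Markov's inequality, the cap changes the run with probability at most $2\eta$. This costs at most $2\eta\mu$ in expectation.
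\end{proof}

\section{A Lower Bound for Random-Order Streams}

We use the following Ruzsa--Szemer\'edi graphs. A matching is \emph{induced} if no other edge joins two of its vertices.

\begin{proposition}[\cite{GKK}]\label{prop:rs}
For every constant $\delta\in(0,1/2)$ and infinitely many $N$, there is a bipartite graph with $N$ vertices on each side whose edge set is a disjoint union of $N^{\Omega(1/\log\log N)}$ induced matchings of size $(1/2-\delta)N$.
\end{proposition}

One of these matchings will be needed for an optimal solution, because further elements span all the vertices that it misses. A $\tau$ fraction of those elements will reveal nothing about which matching it is.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\tau=3-\sqrt6$, let $\delta\le1/20$ be a small constant, and let $N$ be large. Apply Proposition~\ref{prop:rs} with $\delta/2$ and add a few isolated vertices. We obtain induced matchings $E_1,\dots,E_K$ of a common size $s\in[(1/2-\delta)N,N/2]$, and an integer $b=\Theta(\log N)$ that divides $N$ and satisfies $b\ge3\delta^{-2}\log_2N$. Note that $K\le3N$.

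Split each side into \emph{groups} of $b$ vertices so that every $E_j$ misses at most $(1/2+2\delta)b$ vertices of every group. A random partition works, by Hoeffding's inequality and a union bound. Put
\[z=\Big\lceil\frac{(\tau/2+5\delta)\,b}{1-\tau}\Big\rceil,\qquad q=z+\lceil(1/2+3\delta)b\rceil,\qquad \ell=\lceil\log_2N\rceil .\]
Then $q\le2b$ and $\tau q\le z-2\delta b$.

\emph{The matroids.} There is one \emph{slot} for each edge, and there are $q$ slots for each group. An element of the universe is a slot together with a \emph{content}. The content of an edge slot is a label in $\{0,1\}^\ell$. The content of a slot of a group $G$ is a vector of $\F_2^z\times\F_2^G$.

The matroid $\M_1$ is represented over $\F_2$. It has a coordinate for each left vertex, $z$ further coordinates for each left group, and a private coordinate for each slot of a right group. An edge element is represented by the unit vector of its left endpoint, whatever its label. An element of a left group is represented by its content, and an element of a right group by the private coordinate of its slot. The matroid $\M_2$ is defined symmetrically. The ranks are $\Theta(N)$ and the universe has size $N^{O(1)}$.

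\emph{The input.} The set $V$ has one element in each slot. Choose $J\in\{1,\dots,K\}$ and all the labels uniformly and independently. For each group $G$, let $P_G$ be the set of its vertices missed by $E_J$. Choose a uniformly random linear map $f_G:\F_2^z\to\F_2^G$, and let
\[S_G=\{(x,\,f_G(x)+y): x\in\F_2^z,\ y\in\F_2^G\text{ supported on }P_G\}.\]
Fill the slots of $G$ with independent uniform vectors of $S_G$. We have $\dim S_G=z+|P_G|$, so these dimensions add up to $D=2Nz/b+2(N-s)$.

As $q\ge\dim S_G+\delta b$, the contents of $G$ span $S_G$ except with probability $2^{-\delta b}\le N^{-3}$. The vectors of $S_G$ with $x=0$ are exactly those supported on $P_G$. So a basis of every $S_G$, together with $E_J$, is a common independent set, and $\mu(V)\ge D+s$ with probability $1-o(1)$. Conversely, every edge outside $E_J$ has an endpoint in some $P_G$, because $E_J$ is induced, and the unit vector of that endpoint lies in $S_G$. Hence a common independent subset of $V$ has at most $D$ elements outside $E_J$.

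\emph{The prefix hides $J$.} The \emph{prefix} is formed by the first $\lfloor\tau|V|\rfloor$ positions. Let $Z$ consist of the order of the slots, the contents of the group slots in the prefix, and the random bits of the algorithm. Call $Z$ \emph{good} if, in every group, the $x$-parts of the contents in the prefix are linearly independent.

By Hoeffding's inequality, a group has more than $z-\delta b$ slots in the prefix with probability at most $\exp(-2\delta^2b^2/q)\le N^{-3}$. Otherwise its $x$-parts, which are independent uniform vectors, are linearly dependent with probability at most $2^{-\delta b}$. So $Z$ is good with probability $1-o(1)$. The values of $f_G$ at linearly independent points are independent and uniform. A good value of $Z$ thus has the same probability under every value of $J$. Conditioned on it, $J$ is uniform, and the labels are still uniform and independent of everything else.

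\emph{The algorithm misses the early edges of $E_J$.} Suppose that the memory has at most $Ks$ bits, and fix a good value of $Z$. The memory state $\Sigma$ after the prefix is a function of the labels in the prefix. Let $Y_j$ be the list of labels of those edges of $E_j$ that lie in the prefix. These lists are independent, so their mutual informations with $\Sigma$ satisfy $\sum_j\mathrm I(Y_j;\Sigma)\le Ks$.

Now condition on $J=j$. The rest of the stream is independent of $(Y_j,\Sigma)$. Let $R$ be the set of prefix slots of $E_j$ used by the output, with $R=\emptyset$ if the output is invalid. The set $R$ has entropy at most $s$. Given $R$, the output determines $\ell|R|$ bits of $Y_j$. Therefore
\[\ell\cdot\E[\,|R|\mid J=j\,]\le\mathrm I(Y_j;\Sigma)+s .\]
Averaging over $j$ gives $\E|R|\le2s/\ell=o(N)$.

The expected size of the output is thus at most $D+(1-\tau)s+o(N)$, while $\E\,\mu(V)\ge D+s-o(N)$. As $N\to\infty$ and then $\delta\to0$, we have $D/N\to1/(1-\tau)$ and $s/N\to1/2$. The ratio of the two bounds tends to
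\[1-\frac{\tau(1-\tau)}{3-\tau}=2\sqrt6-4 .\]
For $\delta$ small enough, an algorithm as in the statement therefore needs more than $Ks=N^{1+\Omega(1/\log\log N)}$ bits.
\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
The function $f(\rho)=\nu_{1,\rho}(X)$ is concave and piecewise linear. Choose $1/3=\rho_0<\dots<\rho_k=3$ such that $f$ is linear on each $[\rho_{i-1},\rho_i]$. Take an optimal cover at an interior point of the $i$-th interval, and let $U_i$ be the intersection of its first flat with $X$. Then $U_i$ minimizes $r_1(U)+\rho\,r_2(X\setminus U)$ on the whole interval. By Lemma~\ref{lem:nest}, $U_1\subseteq\dots\subseteq U_k$. Put $U_0=\emptyset$ and $U_{k+1}=X$. For $0\le i\le k$, let
\[D_i=U_{i+1}\setminus U_i,\qquad \mathcal N_1^i=(\M_1/U_i)|D_i,\qquad \mathcal N_2^i=(\M_2/(X\setminus U_{i+1}))|D_i .\]
Let $x^i$ be an optimal vertex of the program in Proposition~\ref{prop:minmax}(i) for $\mathcal N_1^i$, $\mathcal N_2^i$ and $\rho_i$. Let $H$ be the union of the supports of the $x^i$. All of this takes polynomial time, because the breakpoints of $f$ are ratios of integers at most $|X|$.

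The dual of the $i$-th program minimizes $r_1(U)+\rho_ir_2(X\setminus U)-r_1(U_i)-\rho_ir_2(X\setminus U_{i+1})$ over $U_i\subseteq U\subseteq U_{i+1}$. The minimum is attained at $U_{i+1}$ if $i<k$, and at $U_i$ if $i>0$. Hence
\begin{align*}
x^i(D_i)&=r_1(U_{i+1})-r_1(U_i)&&\text{if }i<k,\\
x^i(D_i)&=\rho_i\big(r_2(X\setminus U_i)-r_2(X\setminus U_{i+1})\big)&&\text{if }i>0 .
\end{align*}
For $\rho\in[\rho_{j-1},\rho_j]$, let $x=\sum_{i<j}x^i+\sum_{i\ge j}(\rho/\rho_i)\,x^i$. The sums telescope, giving $x(X)=r_1(U_j)+\rho\,r_2(X\setminus U_j)=f(\rho)$. By submodularity, the ranks of the sets $Z\cap D_i$ in the minors $\mathcal N_l^i$ add up to at most $r_l(Z)$. So $x(Z)\le r_1(Z)$ and $x(Z)\le\rho\,r_2(Z)$ for all $Z$. Since $x$ is supported on $H$, we get $\nu_{1,\rho}(H)\ge f(\rho)$. The reverse inequality holds because $H\subseteq X$.

We now bound $|H|$. At the vertex $x^i$, the tight sets of each matroid are closed under union and intersection, so their constraints are spanned by those of a chain. The support of $x^i$ is therefore no larger than the total number of distinct nonempty traces that the two chains leave on it. Distinct traces in one chain have distinct values under $x^i$. These values are positive integers in the first chain and positive multiples of $\rho_i$ in the second, and all are at most $x^i(D_i)$. Using the formula for $x(X)$ at $\rho=3$ and at $\rho=1/3$, we conclude that
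\[|H|\le\sum_ix^i(D_i)+\sum_i\frac{x^i(D_i)}{\rho_i}=f(3)+3f(1/3)\le6\mu(X).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Let $w$ equal $1$ on $B$, $1-\lambda$ on $A$, and $0$ elsewhere. By Proposition~\ref{prop:minmax}(ii), there are $w_1,w_2:V\to[0,1]$ with $w_1+w_2\ge w$ and $\hat r_1(w_1)+\hat r_2(w_2)=m_\lambda(B,A)$. Let $(F_1,F_2)$ be a cover of $B+e$ of total rank $\mu(B)$. By symmetry, assume $e\in F_1$. Define
\begin{align*}
w'_1&=\max(w_1,\lambda\one_{F_1}),& w'_2&=\min(w_2,\,1-\lambda+\lambda\one_{F_2}),\\
w''_1&=\min(w_1,\lambda\one_{F_1}),& w''_2&=\max(w_2-1+\lambda,\,\lambda\one_{F_2}).
\end{align*}
For $0\le s<\lambda$, the sets $\{w'_1>s\}$ and $\{w''_1>s\}$ are the union and the intersection of $\{w_1>s\}$ with $F_1$. Likewise, $\{w''_2>s\}$ and $\{w'_2>s+1-\lambda\}$ are the union and the intersection of $\{w_2>s+1-\lambda\}$ with $F_2$. The other level sets of $w'_l$ are those of $w_l$, and $w''_l\le\lambda$. By submodularity,
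\[\sum_l\hat r_l(w'_l)+\sum_l\hat r_l(w''_l)\le m_\lambda(B,A)+\lambda\mu(B).\]
We have $w''_1+w''_2\ge\lambda$ on $B$. This is clear on $F_2$, and on $B\cap F_1$ it follows from $w_1+w_2\ge1$. Hence $\sum_l\hat r_l(w''_l)\ge\lambda\mu(B)$, and so $\sum_l\hat r_l(w'_l)\le m_\lambda(B,A)$.

Next, $w'_1+w'_2\ge w$. Indeed, if $w'_2(v)<w_2(v)$, then $v\notin F_2$ and $w'_2(v)=1-\lambda$. This suffices unless $v\in B$, and in that case $v\in F_1$ and $w'_1(v)\ge\lambda$.

Finally, $w'_1(e)\ge\lambda$. Raising this value to $1$ costs at most $1-\lambda$ and gives a feasible pair for the weights of $(B+e,A)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coeff}]
Let $g=(20/27)^{1/5}(3/10)^{6/5}$. Then $g^5=0.00054<32/59049$, so $g<2/9$. Define
\[\gamma(t)=\begin{cases}(1-t/3)^{1/5}(1+3t)^{-6/5}&\text{if }t\le7/9,\\[2pt] \frac92\,g\,(1-t)&\text{if }t\ge7/9,\end{cases}
\qquad \beta'=\frac{-\gamma'}{1-\theta^2+(1-2\theta)(1-t)} .\]
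The function $\gamma$ is continuous, with $\gamma(7/9)=g$. Define $\alpha$, $\beta$ and $Q$ by the equations in (ii) and the initial values in (i). Then $\alpha-Q=\gamma$. Also $u'=\theta^2\beta'\ge0$, so $u\ge1$.

On $[0,7/9]$ we compute
\[-\frac{\gamma'}{\gamma}=\frac1{5(3-t)}+\frac{18}{5(1+3t)}=\frac{11-3t}{(3-t)(1+3t)},\qquad Q'=\frac{3(1-t)\,\gamma}{(3-t)(1+3t)}=(t\gamma)' .\]
So $Q=t\gamma$ on this interval. The first expression is positive and decreasing, so $\gamma$ is decreasing and convex there, with $\gamma'\ge-11/3$. From $\gamma(0)=1$ and $g<2/9$ we get $\gamma\le1-t$. On $[7/9,1]$, the function $t\gamma$ decreases, $Q$ increases, and again $\gamma\le1-t$. This proves (i)--(iii), and $\alpha=\gamma+Q>0$.

Property (iv) says that $\Gamma=Q+\frac34(u-1)$ satisfies $\Gamma(1)<1/4$. At $t=7/9$ we have $Q=7g/9$, $\alpha=16g/9$ and $u-1=(1-\alpha)/8$. Hence $\Gamma(7/9)=3/32+11g/18$. On $[7/9,1]$, with $y=\frac34(1-t)$,
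\[\Gamma'=\frac92\,g\cdot\frac{y+3/256}{y+63/64}.\]
The last fraction is concave in $y$, and the mean of $y$ on this interval is $1/12$. By Jensen's inequality, $\Gamma(1)-\Gamma(7/9)\le73g/820$. Therefore
\[\Gamma(1)\le\frac3{32}+\frac29\Big(\frac{11}{18}+\frac{73}{820}\Big)<0.2494 .\qedhere\]
\end{proof}

\end{document}
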